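\documentclass[11pt,a4paper]{article}
\usepackage[margin=30mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathrsfs,enumerate,hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dvg}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sy}{\mathbb{S}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\bad}{\mathcal{Z}}
\newcommand{\Hone}{\mathcal{H}^1}
\newcommand{\eps}{\varepsilon}
\newcommand{\tw}{\mathfrak{t}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sT}{\mathscr{T}}

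\begin{document}

\title{Motion by curvature of disclination lines in the Landau--de Gennes model with elastic anisotropy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We derive curve shortening flow as the law of motion of disclination lines in the three-dimensional Landau--de Gennes gradient flow with unequal elastic constants. The result covers the whole coercive range in which twist costs at least as much as splay and bend, and it holds as long as the limiting curve is smooth and embedded. The proof is based on a relative entropy and needs no energy convergence hypothesis, maximum principle, or monotonicity formula. It also bounds the energy away from the line uniformly in the core size.
\end{abstract}

\tableofcontents

\section{Introduction}

We study the motion of disclination lines, the thread-like defects of nematic liquid crystals. Along a small loop around such a line, the molecular axis makes half a turn. The line carries a large elastic energy per unit length, and a closed disclination therefore shrinks. This mechanism has been discussed in physics since the work of Friedel and de Gennes \cite{FdG}; see \cite{SV} for a recent account. Real materials resist splay, twist, and bend with different strengths, and this anisotropy affects both the structure and the tension of the line \cite{AD}.

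In this paper, we derive the law of motion of disclination lines from the Landau--de Gennes model in the presence of elastic anisotropy. The order parameter $Q$ is a map from the flat torus $\Omega=\R^3/\mathbb{Z}^3$ to the space $\Sy$ of symmetric traceless $(3\times3)$-matrices. Its energy is
\begin{equation}\label{energy}
E_\eps[Q]:=\int_\Omega\Big(\frac{L_1}{2}|\nabla Q|^2+\frac{L_2}{2}|\dvg Q|^2+\frac{L_3}{2}\partial_kQ_{ij}\partial_jQ_{ik}+\frac1{\eps^2}W(Q)\Big)dx,
\end{equation}
where $\eps$ is the size of the defect core and
\[
W(Q):=a_0-\frac{a_1}{2}|Q|^2-\frac{a_2}{3}\tr Q^3+\frac{a_3}{4}|Q|^4,\qquad a_1,a_2,a_3>0.
\]
We choose $a_0$ such that $\min W=0$. Then $W$ vanishes precisely on the projective plane
\[
\N:=\Big\{s\Big(n\otimes n-\frac13I\Big)\,\Big|\,n\in S^2\Big\},\qquad s:=\frac{a_2+\sqrt{a_2^2+24a_1a_3}}{4a_3}.
\]
We normalize $L_1=1$. After an integration by parts, the energy depends on $L_2$ and $L_3$ only through $L:=L_2+L_3$, and it is coercive if $L>-\frac32$. Its $L^2$-gradient flow is
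\begin{equation}\label{flow}
\partial_tQ=\Delta Q+L\,(\nabla\dvg Q)^{\Sy}-\frac1{\eps^2}W'(Q),
\end{equation}
where $(\cdot)^\Sy$ denotes the symmetric traceless part and $W'$ the gradient of $W$ in $\Sy$.

On $\N$-valued fields, (\ref{energy}) reduces to the Oseen--Frank energy with splay and bend constants $K_1=K_3=(2+L)s^2$ and twist constant $K_2=2s^2$. We work in the range
\begin{equation}\label{range}
-\tfrac32<L\le0,
\end{equation}
that is, $K_1=K_3\le K_2$. In this regime one expects wedge disclinations, around which the director turns in the plane normal to the line \cite{AD}. With
\[
\mu:=1+\frac L2,\qquad c_0:=\frac\pi2s^2,
\]
a wedge line has tension $\mu c_0|\log\eps|$ and friction coefficient $c_0|\log\eps|$ to leading order. Balancing the two forces suggests that the line $\Gamma(t)$ moves by
\begin{equation}\label{csf}
\text{normal velocity}=\mu H\qquad\text{on }\Gamma(t),
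\end{equation}
where $H$ is the curvature vector.

For the complex Ginzburg--Landau equation, the corresponding limit is well understood. Lin \cite{Lin} and Jerrard and Soner \cite{JS} treated smooth evolutions, and Bethuel, Orlandi, and Smets \cite{BOS} proved convergence to a Brakke flow. Related results concern the abelian Higgs model \cite{PPS} and thresholding \cite{LY}. The smooth theory rests on testing the energy with the squared distance to $\Gamma(t)$, an argument that also confines the energy of (\ref{flow}) when $L=0$. Both this argument and the monotonicity formula in \cite{BOS} use that the energy flux and the momentum density are the same vector field. This is false for $L\neq0$. Moreover, (\ref{flow}) is then a strongly coupled system, and the usual maximum principle for $|Q|$ is lost.

The asymptotic analysis of disclination lines in the Landau--de Gennes model has concentrated on the static problem with $L=0$. Canevari \cite{Can} showed that the energy of minimizers concentrates on straight segments, and Canevari and Orlandi \cite{CO} proved $\Gamma$-convergence. Canevari, Fu, and Wang \cite{CFW1,CFW2} recently treated minimizers for more general vacuum manifolds, with estimates that are uniform in $\eps$. With unequal elastic constants, results are available for point defects in thin films \cite{BPP} and for minimizers of bounded energy \cite{CL}. Lin, Wang, and Zhang \cite{LWZ} determined the tension of the isotropic--nematic interface for $-\frac32<L<0$. We do not know of an earlier rigorous derivation of a law of motion for disclination lines with $L\ne0$.

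We prove (\ref{csf}) in the whole range (\ref{range}). The following theorem summarizes the result; the quantitative statements are Theorem \ref{main} and Corollary \ref{compact}.

\begin{thm}
Assume (\ref{range}), and let $\{\Gamma(t)\}_{t\in[0,T]}$ be a smooth evolution by (\ref{csf}) of finitely many disjoint, closed, embedded curves. Let $Q_\eps$ solve (\ref{flow}) with well-prepared initial data. Then:
\begin{itemize}
\item For every $t\in[0,T]$, the measures $\frac{1}{2|\log\eps|}|\nabla Q_\eps(t)|^2dx$ converge to $c_0\Hone\llcorner\Gamma(t)$ as $\eps\to0$.
\item If the initial excess energy is bounded, then the potential energy and the energy away from $\Gamma(t)$ stay bounded. A subsequence of $Q_\eps$ converges to an $\N$-valued field that is non-orientable around $\Gamma(t)$ for every $t\in[0,T]$.
\end{itemize}
\end{thm}

The sign of $L$ is essential. We do not treat $L>0$, where we expect a different law (Remark \ref{positive}). We also do not go past singularities of (\ref{csf}) in general, nor identify the equation satisfied by the limit field away from the line.

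The proof compares a weighted energy with the length of $\Gamma(t)$. Weighted energies in normal coordinates, paired with a functional that confines the defect, were used by Jerrard \cite{JerW} for wave equations. Our Gr\"onwall argument follows the relative entropy method for interfaces \cite{FLS}. In particular, we couple two stability estimates and absorb a small multiple of the relative dissipation, as is done for anisotropic mean curvature flow in \cite[Section 5]{LSU}. The lower bounds rely on the ball construction of Jerrard and Sandier \cite{Jer,San}.

Two difficulties come from the anisotropy. First, the elastic energy is the sum of a Dirichlet term and a nonnegative twist term only for fields with values in $\N$. We therefore split $Q_\eps$ into a slowly varying part, which lies in $\N$ outside a small set, and an almost orthogonal remainder. The errors of this splitting are summable over its scale, so a hole-filling iteration \cite{Wid} removes them. Second, the twist contributes to the stress at a size that the relative entropy does not control. We transport the normal planes of $\Gamma(t)$ rigidly, so that the dangerous part of the stress is tested only with an infinitesimal rotation. The balance of angular momentum then shows that this term is of lower order.

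Section \ref{sec:prelim} collects the properties of the elastic energy, constructs the calibration, and introduces well-prepared data. Section \ref{sec:flow} contains the energy identity and the separation of scales for (\ref{flow}). The convergence theorem is stated and proved in Section \ref{sec:conv}.

\subsection*{Notation}

We write $\Lambda:=|\log\eps|$ and denote the norm of $L^2(\Omega)$ by $\|\cdot\|$. Integrals without a domain are taken over $\Omega$. Repeated indices $i,j,k,l$ are summed from $1$ to $3$, and $\epsilon_{ijk}$ is the Levi-Civita symbol. For matrices, $P:Q=P_{ij}Q_{ij}$ and $[A,Q]=AQ-QA$. Gradients of $\Sy$-valued maps are triples $G=(G_1,G_2,G_3)\in\Sy^3$. The disc of radius $r$ around $0\in\R^2$ is $\DD_r$, and $|\Gamma|$ is the length of $\Gamma$.

Positive constants $c,C$ may change from line to line. They depend on $L$, $W$, the evolution $\{\Gamma(t)\}_{t\in[0,T]}$, and the auxiliary objects fixed below, but never on $\eps$, $t$, the solution, or the parameters $M$ and $p$ introduced later.

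\section{Elastic anisotropy and disclination lines}\label{sec:prelim}

This section prepares the algebraic and geometric tools. We assume (\ref{range}) from now on.

\subsection{The elastic energy}

Among the densities that give the same energy (\ref{energy}), we choose
\[
e_\eps(Q):=f(\nabla Q)+\frac1{\eps^2}W(Q),\qquad f(G):=\frac12|G|^2+\frac L2(G_k)_{ij}(G_j)_{ik}.
\]
Let $F_k(G)\in\Sy$ be the gradient of $f$ with respect to $G_k$. Then (\ref{flow}) reads
\begin{equation}\label{flow2}
\partial_tQ=\partial_kF_k(\nabla Q)-\eps^{-2}W'(Q).
\end{equation}
The minimum of $W$ is nondegenerate in the directions normal to $\N$ (see, e.g., \cite{Can}). Together with the quartic growth, this gives
\begin{equation}\label{nondeg}
W(Q)\ge c\dist^2(Q,\N)\qquad\text{for all }Q\in\Sy.
\end{equation}
We fix $\sigma>0$ and a smooth, compactly supported map $\Pi:\Sy\to\Sy$ that equals the nearest-point projection onto $\N$ on $\{\dist(\cdot,\N)\le3\sigma\}$. Note that $|\Pi(Q)-Q|\le C\dist(Q,\N)$. Finally, we define the twist
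\[
\tw(P,G):=\frac{\sqrt{|L|}}{s}\,\epsilon_{ikj}P_{il}(G_k)_{jl},\qquad P\in\Sy,\ G\in\Sy^3.
\]

\begin{lem}\label{algebra}
\begin{enumerate}[(i)]
\item For $R\in H^1(\Omega;\Sy)$ we have $\int f(\nabla R)\ge\frac12(1+\frac23L)\|\nabla R\|^2$. If $w$ is smooth and positive, then
$\int wf(\nabla R)\ge c\|\nabla R\|^2-C\|R\|^2$,
with constants depending on $\min w$ and $\|w\|_{C^1}$.
\item For skew-symmetric $A$, we have $A_{jk}F_k(G):G_j=F_k(G):[A,G_k]$ and $W'(Q):[A,Q]=0$.
\item If $P\in\N$ and $G,G'\in(T_P\N)^3$, then
\begin{align}
f(G)&=\frac\mu2|G|^2+\frac12\tw(P,G)^2,\label{split}\\
F_k(G):G'_k&=\mu\,G_k:G'_k+\tw(P,G)\,\tw(P,G').\label{polar}
\end{align}
\item A non-contractible loop in $\N$ has length at least $\ell:=\sqrt2\pi s$, and $c_0=\ell^2/(4\pi)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) We have $2\int f(\nabla R)=\|\nabla R\|^2+L\|\dvg R\|^2$. The first claim follows from Plancherel's theorem and the inequality $|R\xi|^2\le\frac23|R|^2|\xi|^2$ for $R\in\Sy$, $\xi\in\R^3$. For the second claim, apply the first to $\sqrt wR$ and use Young's inequality.

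(ii) For $O\in SO(3)$, the function $f$ is invariant under $G_k\mapsto O_{kj}OG_jO^T$, and $W$ is invariant under $Q\mapsto OQO^T$. Differentiate along $O=e^{hA}$ at $h=0$.

(iii) Write $P=s(n\otimes n-\frac13I)$ and $G_k=s(n\otimes Ne_k+Ne_k\otimes n)$ with a matrix $N$ satisfying $N^Tn=0$. After a rotation, $n=e_3$ and $N_{3k}=0$. Then $|G|^2=2s^2|N|^2$ and
\begin{gather*}
(G_k)_{ij}(G_j)_{ik}=s^2\big(|Nn|^2+\tr N^2\big)=s^2\big(|N|^2-(N_{21}-N_{12})^2\big),\\
\epsilon_{ikj}P_{il}(G_k)_{jl}=s^2\epsilon_{ikj}n_iN_{jk}=s^2(N_{21}-N_{12}).
\end{gather*}
Since $L\le0$, this proves (\ref{split}). Polarization gives (\ref{polar}).

(iv) The covering $S^2\to\N$ multiplies lengths by $\sqrt2s$, and a non-contractible loop lifts to a path between antipodal points.
\end{proof}

For an $\N$-valued field with director $n$, the computation shows that $\tw(Q,\nabla Q)=\sqrt{|L|}\,s\,n\cdot\curl n$. Thus (\ref{split}) is the classical reduction to the Oseen--Frank energy.

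\begin{rmk}\label{positive}
For $L>0$, the twist enters (\ref{split}) with a negative sign. Around the $x_3$-axis, with polar angle $\theta$, the profile $n=(0,\cos\frac\theta2,\sin\frac\theta2)$ then has tension $(1+\frac L4)c_0\Lambda<\mu c_0\Lambda$. Hence wedge lines are not minimal. Twist lines single out a direction in the normal plane, and heuristically their friction depends on this direction. We therefore do not expect a closed equation for the curve alone when $L>0$. We do not prove this.
\end{rmk}

\subsection{Calibrations for curves moving by curvature}

Let $\Gamma(t)=\gamma(t,\Gamma(0))$, $t\in[0,T]$, be a smooth family of closed embedded one-dimensional submanifolds of $\Omega$, with $\gamma(0,z)=z$ and $\partial_t\gamma=\mu H$. Let $d(t,x):=\dist(x,\Gamma(t))$, and note that $d<1$. We choose a smooth orthonormal frame $(\tau,\nu_1,\nu_2)(t,z)$ with $\tau$ tangent to $\Gamma(t)$, and set
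\[
\Phi(t,z,y):=\gamma(t,z)+y_1\nu_1+y_2\nu_2,\qquad J(t,z,y):=1-H\cdot(y_1\nu_1+y_2\nu_2).
\]
We fix $r_0>0$ so small that $\Phi(t,\cdot)$ is a diffeomorphism from $\Gamma(0)\times\DD_{4r_0}$ onto $\{d<4r_0\}$, with $d\circ\Phi=|y|$ and $\frac12\le J\le\frac32$. Through $\Phi$ we regard $\tau,\nu_1,\nu_2,H,J$ as functions of $(t,x)$. In these coordinates,
\begin{equation}\label{volume}
dx=J\,dy\,d\Hone\llcorner\Gamma(t),\qquad|\nabla v|^2=|\nabla_yv|^2+|\partial_\tau v|^2,
\end{equation}
where $\partial_\tau:=\tau\cdot\nabla$. We write $\DD:=\DD_{2r_0}$ and $\omega(t):=\{d(t,\cdot)<2r_0\}$.

Let $\chi$ be a smooth cutoff with values in $[0,1]$, equal to $1$ on $[0,2r_0]$ and to $0$ on $[3r_0,\infty)$. Our calibration consists of a velocity $B$ and a weight $w$, defined by
\[
B\circ\Phi:=\chi(|y|)\,\partial_t\Phi,\qquad w:=\chi(d)\big(J^{-1}+d^2\big)+1-\chi(d),
\]
with $B=0$ and $w=1$ on $\{d\ge3r_0\}$. Both are smooth, and $w\ge\frac23$. We abbreviate
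\[
D_t:=\partial_t+B\cdot\nabla,\qquad g:=\partial_tw+\dvg(wB),\qquad\partial_kB_j=S_{jk}+A_{jk},
\]
with $S$ symmetric and $A$ skew-symmetric.

\begin{lem}\label{calib}
On $\Omega$ we have
\begin{equation}\label{cal1}
|w-1|+|wB-\mu\nabla w|\le Cd.
\end{equation}
On $\omega(t)$ we have, for $a,b\in\{1,2\}$,
\begin{gather}
\big|g+\mu|H|^2J^{-1}\big|\le Cd^2,\label{cal2}\\
\nu_a\cdot S\nu_b=0,\qquad|\tau\cdot S\nu_a|\le Cd.\label{cal3}
\end{gather}
\end{lem}

\begin{proof}
On $\Gamma(t)$ we have $w=1$, $\nabla w=H$, and $B=\mu H$. This gives (\ref{cal1}).

The Jacobian of $\Phi$ is $|\partial_z\gamma|J$, and $\partial_t|\partial_z\gamma|=-\mu|H|^2|\partial_z\gamma|$. By Liouville's formula, in $\omega(t)$,
\[
g\circ\Phi=\frac{\partial_t\big((w\circ\Phi)|\partial_z\gamma|J\big)}{|\partial_z\gamma|J}=\frac{\partial_t\big(|\partial_z\gamma|(1+|y|^2J)\big)}{|\partial_z\gamma|J},
\]
which gives (\ref{cal2}).

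Differentiating $B\circ\Phi=\partial_t\Phi$ in $y_a$ gives $(\nabla B)\nu_a=\partial_t\nu_a$ throughout $\omega(t)$. Hence $2\nu_a\cdot S\nu_b=\partial_t(\nu_a\cdot\nu_b)=0$. Differentiating in $z$ at $y=0$ gives $\nu_a\cdot(\nabla B)\tau=\nu_a\cdot\partial_t\tau$ on $\Gamma(t)$. Therefore $2\tau\cdot S\nu_a=\partial_t(\tau\cdot\nu_a)=0$ on $\Gamma(t)$, and (\ref{cal3}) follows.
\end{proof}

\subsection{Well-prepared initial data}

For $(z,r)\in\Gamma(0)\times(r_0,2r_0)$, we call the circle $\Phi(t,z,\partial\DD_r)$ a \emph{meridian} at time $t$. We measure sets of meridians by $dz\,dr$, where $dz$ is arc length on $\Gamma(0)$. A loop in $\Sy$ is \emph{essential} if it stays at distance less than $\sigma$ from $\N$ and its image under $\Pi$ is not contractible in $\N$. For a field $Q(t,x)$ we set
\[
\sT(t):=\big|\{(z,r)\mid Q(t,\cdot)\text{ is not essential on }\Phi(t,z,\partial\DD_r)\}\big|.
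\]

\begin{dfn}\label{prepared}
Let $1\le M\le\Lambda$. A field $Q_0\in C^\infty(\Omega;\Sy)$ has \emph{excess at most $M$} if
\begin{enumerate}[(i)]
\item $E_\eps[Q_0]\le\mu c_0\Lambda|\Gamma(0)|+M$,
\item $\int d(0,\cdot)\big(|\nabla Q_0|^2+\eps^{-2}W(Q_0)\big)\le M$,
\item $\Lambda\,\sT(0)\le M$.
\end{enumerate}
A family $Q_{\eps,0}$ is \emph{well-prepared} if it has excess at most $M_\eps=o(\Lambda)$.
\end{dfn}

Such data exist under the natural topological condition, which holds for instance if $\Gamma(0)$ lies in an embedded ball.

\begin{lem}\label{data}
If $\Gamma(0)$ is null-homologous modulo $2$, then there are fields $Q_{\eps,0}$ with excess at most $C$ and $\sT(0)=0$ for all small $\eps$.
\end{lem}

\begin{proof}
The mod $2$ intersection number with a chain bounding $\Gamma(0)$ defines a real line bundle $\mathcal L$ on $\Omega\setminus\Gamma(0)$, with transition functions $\pm1$, that is non-orientable along meridians. On each component we choose a normal frame $(\nu_1',\nu_2')$ such that $\mathcal L$ is orientable along the parallel curves of this frame. This can be achieved by adding one full turn to the frame if necessary. With $\theta$ the polar angle in this frame,
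\[
n:=\cos\tfrac\theta2\,\nu_1'+\sin\tfrac\theta2\,\nu_2'
\]
is a section of $\mathcal L\otimes\R^3$ on the punctured tube. By transversality, its restriction to $\{0<d\le2r_0\}$ extends to a smooth section $v$ on $\Omega\setminus\Gamma(0)$ with finitely many nondegenerate zeros.

The field $Q_*:=s(|v|^{-2}v\otimes v-\frac13I)$ is single-valued. Near a zero $x_*$ of $v$ we have $|\nabla Q_*|\le C|x-x_*|^{-1}$, which is square integrable. In $\omega(0)$ we have $|\nabla Q_*|^2=\frac{s^2}{2d^2}+O(1)$. Moreover, $n\cdot\curl n=O(1)$ there, because $n$ and its derivatives in $y$ lie in the normal plane. By (\ref{split}), $f(\nabla Q_*)=\frac{\mu s^2}{4d^2}+O(1)$ in $\omega(0)$.

We obtain $Q_{\eps,0}$ by cutting $Q_*$ off smoothly within distance $\eps$ of $\Gamma(0)$ and of the zeros of $v$. The modified region has volume $O(\eps^2)$, and the energy density on it is $O(\eps^{-2})$. Integration with (\ref{volume}) gives (i) and (ii), and every meridian is essential.
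\end{proof}

\section{The Landau--de Gennes flow}\label{sec:flow}

In this section we record the balance laws of (\ref{flow}) and decompose its solutions by scale. By Lemma \ref{algebra}(i), the system is strongly parabolic. Its nonlinearity is cubic, and hence subcritical with respect to the energy. For smooth data it therefore has a unique global smooth solution, along which $E_\eps$ is nonincreasing.

From now on, $Q$ is a solution whose initial datum has excess at most $M\in[1,\Lambda]$, and $\eps$ is small. By Lemma \ref{algebra}(i) and (\ref{nondeg}), we have at all times
\begin{equation}\label{apriori}
\|\nabla Q\|^2+\eps^{-2}\int W(Q)+\eps^{-2}\|\dist(Q,\N)\|^2\le C\Lambda,\qquad\|Q\|\le C.
\end{equation}

\subsection{The weighted energy identity}

\begin{lem}\label{identity}
Let $\zeta(G):=wB_jG_j-\partial_kw\,F_k(G)$. Then
\[
\frac{d}{dt}\int w\,e_\eps(Q)=-\int w|D_tQ|^2+I_1+I_2+I_3,
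\]
where, with $F_k=F_k(\nabla Q)$,
\begin{align*}
I_1&:=\int D_tQ:\zeta(\nabla Q),\\
I_2&:=\int g\,e_\eps(Q)-wS_{jk}F_k:\partial_jQ,\\
I_3&:=\int\partial_tQ:[wA,Q]+F_k:[\partial_k(wA),Q].
\end{align*}
\end{lem}

\begin{proof}
Equation (\ref{flow2}) gives the balances of energy and momentum,
\[
\partial_te_\eps=\partial_k(F_k:\partial_tQ)-|\partial_tQ|^2,\qquad\partial_je_\eps=\partial_k(F_k:\partial_jQ)-\partial_tQ:\partial_jQ.
\]
Hence
\[
D_te_\eps=\partial_k(F_k:D_tQ)-\partial_kB_j\,F_k:\partial_jQ-|D_tQ|^2+D_tQ:B_j\partial_jQ.
\]
Multiplying by $w$ and integrating by parts, we obtain the claim with $-\int wA_{jk}F_k:\partial_jQ$ in place of $I_3$. By Lemma \ref{algebra}(ii), this term equals
\[
-\int F_k:[wA,\partial_kQ]=\int\partial_kF_k:[wA,Q]+F_k:[\partial_k(wA),Q].
\]
Now insert (\ref{flow2}) and use $W'(Q):[A,Q]=0$.
\end{proof}

\subsection{Separation of scales}

Let $\eta$ be a smooth, nonnegative, radial mollifier supported in the unit ball. For an integer $p$ with $0\le p\le p_*:=\lfloor\Lambda/2\rfloor$, let $\delta=\delta_p:=e^p\eps$. Note that $\delta\le\sqrt\eps$, so that $\delta\Lambda^2\le C$. Convolving in space only, we define
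\[
P:=\eta_\delta*\Pi(Q),\qquad U:=\Pi(P),\qquad R:=Q-U,\qquad\bad(t):=\{\dist(P(t,\cdot),\N)\ge2\sigma\}.
\]
Outside the closed set $\bad$, the field $U$ takes values in $\N$, so all its first derivatives lie in $T_U\N$. The errors of the splitting $Q=U+R$ are measured by
\[
\alpha(t):=\delta^{-2}\|\dist(Q,\N)\|^2+\sum_{\xi\in2\pi\mathbb Z^3}\min\{\delta^2|\xi|^4,\delta^{-2}\}\,|\hat Q(t,\xi)|^2.
\]
We add the subscript $p$ to these objects only when several scales are involved.

\begin{lem}\label{scales}
At every time, the following estimates hold.
\begin{enumerate}[(i)]
\item $|U|+\delta|\nabla P|+\delta|\nabla U|\le C$ and $\|\nabla P\|^2+\|\nabla U\|^2+\alpha\le C\Lambda$.
\item $\delta^{-2}\big(\|Q-P\|^2+\|R\|^2+|\bad|\big)+\delta^2\|\nabla^2U\|^2\le C\alpha$.
\item If $b$ is a field of bilinear forms on $\Sy^3$, then $|\int b(\nabla R,\nabla U)|\le C\|b\|_{C^1}(\alpha+1)$.
\item $\|D_tP\|+\|D_tU\|+\delta\|\nabla D_tU\|\le C(\|D_tQ\|+1)$.
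\item $\sum_{q=0}^p\alpha_q\le C\big(\|\nabla R_p\|^2+\eps^{-2}\int W(Q)+\alpha_p\big)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) This follows from (\ref{apriori}), the boundedness of $\Pi$ and $\Pi'$, and the inequality $\min\{\delta^2|\xi|^4,\delta^{-2}\}\le|\xi|^2$.

(ii) We have $|1-\hat\eta(\xi)|\le C\min\{|\xi|^2,1\}$ and $|\hat\eta(\xi)|\le C\min\{1,|\xi|^{-2}\}$. Write $P=\eta_\delta*Q+\eta_\delta*(\Pi(Q)-Q)$. Plancherel's theorem gives
\[
\delta^{-2}\|Q-P\|^2+\delta^2\|\nabla^2P\|^2\le C\alpha.
\]
It follows that $\|\dist(P,\N)\|^2\le C\delta^2\alpha$, which bounds $|\bad|$ and $\|P-U\|$, and hence $\|R\|$. Finally, $|\nabla^2U|\le C|\nabla^2P|+C|\nabla P|^2$, and an integration by parts gives $\||\nabla P|^2\|\le C\|P\|_{L^\infty}\|\nabla^2P\|$.

(iii) Move the derivative off $R$. By (i) and (ii), $\|R\|\|\nabla^2U\|\le C\alpha$ and
\begin{equation}\label{small}
\|R\|\big(\|\nabla U\|+\|\nabla Q\|\big)\le C\delta\Lambda\le C.
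\end{equation}

(iv) We have
\[
D_tP(x)=\eta_\delta*\big(\Pi'(Q)D_tQ\big)(x)+\int\eta_\delta(x-x')\big(B(x)-B(x')\big)\cdot\nabla\big(\Pi(Q)\big)(x')\,dx'.
\]
The kernel in the last term is supported in $\{|x-x'|\le\delta\}$ and bounded by $C\delta^{-2}$. Its gradient in $x$ is bounded by $C\delta^{-3}$. Therefore
\[
\|D_tP\|+\delta\|\nabla D_tP\|\le C\|D_tQ\|+C\delta\|\nabla Q\|.
\]
The claim follows from $D_tU=\Pi'(P)D_tP$, (i), and (\ref{apriori}).

(v) Summing geometric series, we find
\[
\sum_{q=0}^p\delta_q^{-2}\le C\eps^{-2},\qquad\sum_{q=0}^p\min\{\delta_q^2|\xi|^4,\delta_q^{-2}\}\le C\min\{\delta_p^2|\xi|^4,|\xi|^2\}.
\]
Since $\hat Q=\hat R_p+\hat U_p$, the left-hand side of (v) is at most
\[
C\Big(\eps^{-2}\int W(Q)+\|\nabla R_p\|^2+\delta_p^2\|\nabla^2U_p\|^2\Big).
\]
Now apply (ii).
\end{proof}

\section{Convergence of the Landau--de Gennes flow to motion by curvature}\label{sec:conv}

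This section is devoted to the following quantitative form of the convergence result.

\begin{thm}\label{main}
Let $-\frac32<L\le0$, and let $\{\Gamma(t)\}_{t\in[0,T]}$ be a smooth embedded solution of (\ref{csf}). There are $C,\eps_0>0$ with the following property. If $\eps\le\eps_0$, $1\le M\le\Lambda$, and $Q$ solves (\ref{flow}) with an initial datum of excess at most $M$, then for every $t\in[0,T]$:
\begin{enumerate}[(i)]
\item the field is controlled away from the line and is transported with it,
\[
\int\Big(d^2|\nabla Q|^2+|\nabla Q|+\frac{W(Q)}{\eps^2}+\tw(\Pi(Q),\nabla Q)^2\Big)dx+\int_0^t\|D_tQ\|^2dt'\le CM;
\]
\item the disclination persists, $\Lambda\,\sT(t)\le CM$;
\item the energy concentrates on $\Gamma(t)$: for all $\varphi\in C^1(\Omega)$,
\begin{align*}
\Big|\frac1{2\Lambda}\int\varphi|\nabla Q|^2dx-c_0\int_{\Gamma(t)}\varphi\,d\Hone\Big|&\le C\|\varphi\|_{C^1}\sqrt{M/\Lambda},\\
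\Big|\frac1\Lambda E_\eps[Q(t)]-\mu c_0|\Gamma(t)|\Big|&\le C\sqrt{M/\Lambda}.
\end{align*}
\end{enumerate}
\end{thm}

For $L<0$, the bound on $\tw$ says that the line is of wedge type to leading order. For bounded $M$, estimate (i) has the optimal order in $\eps$, since a field with essential meridians has a nonzero amount of energy away from the line.

We first show that the relative entropy is coercive up to the energy missing from the normal discs of $\Gamma(t)$. We then estimate its growth, and bound the missing energy by a ball construction in space and time. Gr\"onwall's lemma at each scale $\delta_p$ and an iteration over $p$ complete the proof.

\subsection{The relative entropy}

\begin{dfn}
The relative entropy is
\[
\sE(t):=\int w\,e_\eps(Q)\,dx-\mu c_0\Lambda|\Gamma(t)|.
\]
For a given scale $\delta_p$, we abbreviate $\tw:=\tw(U,\nabla U)$ and define the energy of a normal disc and the total deficit by
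\[
m(t,z):=\frac12\int_\DD\big(|\nabla_yU|-1\big)^2dy,\qquad\sD(t):=\int_{\Gamma(t)}(c_0\Lambda-m)_+\,d\Hone.
\]
The quantity to be controlled is
\begin{align*}
\sC(t):={}&\int\Big(|\nabla R|^2+\frac{W(Q)}{\eps^2}+\tw^2+d^2|\nabla U|^2+|\nabla U|\Big)dx\\
&+\int_{\omega(t)}|\partial_\tau U|^2dx+\int_{\Gamma(t)}(m-c_0\Lambda)_+\,d\Hone.
\end{align*}
\end{dfn}

Subtracting $1$ in the definition of $m$ gains an $L^1$-norm, because
\begin{equation}\label{mident}
\frac12\int_\DD|\nabla_yU|^2dy=m+\int_\DD|\nabla_yU|\,dy-\frac12|\DD|.
\end{equation}
We will need this gain for the rotational term $I_3$. By (\ref{cal1}) and Definition \ref{prepared},
\begin{equation}\label{initial}
\sE(0)\le CM.
\end{equation}

\begin{lem}\label{coercive}
At every time, $c\,\sC\le\sE+\mu\sD+C(\alpha+1)$.
\end{lem}

\begin{proof}
Lemma \ref{scales}(iii), Lemma \ref{algebra}(i), and $\|R\|\le C$ give
\[
\int wf(\nabla Q)\ge\int wf(\nabla U)+c\|\nabla R\|^2-C(\alpha+1).
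\]
Outside $\bad$ we apply (\ref{split}) to $\nabla U$. On $\bad$, both sides of (\ref{split}) are $O(\delta^{-2})$, and $\delta^{-2}|\bad|\le C\alpha$. Thus
\[
\int wf(\nabla U)\ge\int w\Big(\frac\mu2|\nabla U|^2+\frac12\tw^2\Big)-C\alpha.
\]
We have $w=J^{-1}+d^2$ in $\omega(t)$ and $w\ge\frac23$ everywhere. Hence (\ref{volume}) and (\ref{mident}) yield
\[
\frac12\int w|\nabla U|^2\ge\int_{\Gamma(t)}\Big(m+\int_\DD|\nabla_yU|\,dy\Big)d\Hone+c\int d^2|\nabla U|^2+c\int_{\omega(t)}|\partial_\tau U|^2-C.
\]
The remaining contributions to $\int|\nabla U|$ come from $\partial_\tau U$ in $\omega(t)$ and from $\nabla U$ outside $\omega(t)$. They are bounded by a constant plus the corresponding squares. The claim follows by writing $m-c_0\Lambda=(m-c_0\Lambda)_+-(c_0\Lambda-m)_+$.
\end{proof}

\subsection{Stability of the relative entropy}

\begin{lem}\label{stability}
For all $t\in[0,T]$,
\[
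\sE(t)+\frac13\int_0^t\|D_tQ\|^2dt'\le CM+C\int_0^t(\sC+\sD+\alpha)\,dt'.
\]
\end{lem}

\begin{proof}
By Lemma \ref{identity}, $w\ge\frac23$, and $\frac d{dt}|\Gamma(t)|=-\mu\int_{\Gamma(t)}|H|^2d\Hone$, we have
\begin{equation}\label{dE}
\frac{d}{dt}\sE\le-\frac23\|D_tQ\|^2+I_1+I_2+I_3+\mu^2c_0\Lambda\int_{\Gamma(t)}|H|^2d\Hone.
\end{equation}
We estimate the three integrals in turn.

\smallskip
\emph{The flux term.} We split
\[
I_1=\int D_tQ:\zeta(\nabla R)+\int D_tU:\zeta(\nabla U)+\int D_tR:\zeta(\nabla U).
\]
The first integral is at most $C\|D_tQ\|\,\sC^{1/2}$. Outside $\bad$, we apply (\ref{polar}) with $G=\nabla U$ and $G'_k=\partial_kw\,D_tU$ to obtain
\[
D_tU:\zeta(\nabla U)=D_tU:\big((wB-\mu\nabla w)\cdot\nabla\big)U-\tw\,\tw(U,G').
\]
By (\ref{cal1}), this is bounded by $C|D_tU|(d|\nabla U|+|\tw|)$. On $\bad$ we use $|\nabla U|\le C/\delta$. By Lemma \ref{scales}(ii) and (iv), the second integral is therefore at most $C(\|D_tQ\|+1)(\sC+\alpha)^{1/2}$.

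For the third integral, set $K(t):=\int R:\zeta(\nabla U)$. Then $|K|\le C$ by (\ref{small}), and
\[
\int D_tR:\zeta(\nabla U)=\frac{dK}{dt}-\int R:(D_t+\dvg B)\big(\zeta(\nabla U)\big).
\]
The last integrand is bounded by $C|R|(|\nabla D_tU|+|\nabla U|)$. By Lemma \ref{scales}(ii), (iv) and (\ref{small}), its integral is at most $C\alpha^{1/2}(\|D_tQ\|+1)+C$. Young's inequality now gives
\begin{equation}\label{I1}
I_1\le\frac{dK}{dt}+\frac16\|D_tQ\|^2+C(\sC+\alpha+1).
\end{equation}

\smallskip
\emph{The stress term.} Apart from the potential, the integrand of $I_2$ is a quadratic form in $\nabla Q$ with smooth coefficients. By Lemma \ref{scales}(iii),
\[
I_2\le\int\big(gf(\nabla U)-wS_{jk}F_k(\nabla U):\partial_jU\big)+C(\sC+\alpha+1).
\]
The part of the integral outside $\omega(t)$ is bounded by $C\int d^2|\nabla U|^2$. In $\omega(t)\setminus\bad$, we use (\ref{split}) and (\ref{polar}), this time with $G'_k=S_{jk}\partial_jU$. The integrand becomes
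\[
\frac g2\big(\mu|\nabla U|^2+\tw^2\big)-\mu wS_{jk}\partial_jU:\partial_kU-w\,\tw\,\tw(U,G').
\]
Expanding in the frame $(\tau,\nu_1,\nu_2)$ and using (\ref{cal3}), we find
\[
|S_{jk}\partial_jU:\partial_kU|\le C|\partial_\tau U|\big(|\partial_\tau U|+d|\nabla U|\big),\qquad|G'|\le C\big(|\partial_\tau U|+d|\nabla U|\big).
\]
Together with (\ref{cal2}), this shows that the integrand equals
\[
-\frac{\mu^2|H|^2}{2J}|\nabla_yU|^2+O\big(|\partial_\tau U|^2+d^2|\nabla U|^2+\tw^2\big).
\]
On $\omega(t)\cap\bad$, the same formula holds with an error $O(\delta^{-2})$. By (\ref{volume}) and (\ref{mident}), we conclude that
\begin{align}
I_2+\mu^2c_0\Lambda\int_{\Gamma(t)}|H|^2d\Hone&\le\mu^2\int_{\Gamma(t)}|H|^2(c_0\Lambda-m)\,d\Hone+C(\sC+\alpha+1)\nonumber\\
&\le C(\sC+\sD+\alpha+1).\label{I2}
\end{align}

\smallskip
\emph{The rotational term.} Since $\partial_tQ=D_tQ-B_j\partial_jQ$, we have $|I_3|\le C\int|Q|(|D_tQ|+|\nabla Q|)$. Using $\|Q\|\le C$, $|Q|\le C+|R|$, and (\ref{small}), we obtain
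\begin{align}
|I_3|&\le C\|D_tQ\|+C\int|\nabla U|+C\|\nabla R\|+C\|R\|\|\nabla Q\|\nonumber\\
&\le\frac16\|D_tQ\|^2+C(\sC+1).\label{I3}
\end{align}

We insert (\ref{I1})--(\ref{I3}) into (\ref{dE}) and integrate in time. The claim follows from $|K|\le C$, (\ref{initial}), and $M\ge1$.
\end{proof}

\subsection{Control of the deficit}

We need the following planar lower bound. It is a variant of the ball construction \cite{Jer,San}, and we include the proof.

\begin{lem}\label{balls}
Let $\Sigma\subset\R^2$ be a closed disc or annulus centered at $0$, whose boundary circles have radii in $[\varrho_0,\varrho_1]\subset(0,\infty)$. Let $\tilde P:\Sigma\to\Sy$ be Lipschitz, and set $V:=\Pi(\tilde P)$ and $h:=\dist(\tilde P,\N)$. Assume that $h<2\sigma$ on $\partial\Sigma$ and that $V$ is non-contractible on exactly one boundary circle. Then, for $\delta\in(0,1)$,
\[
\frac12\int_\Sigma\big(|\nabla V|-1\big)^2dy\ge c_0|\log\delta|-C(1+X+Y),
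\]
where
\[
X:=\frac1\delta\int_{\{h\ge2\sigma\}}|\nabla\tilde P|\,dy,\qquad Y:=\int_{\partial\Sigma}|\nabla_{\mathrm{tan}}V|^2d\Hone,
\]
and $C$ depends only on $\varrho_0$, $\varrho_1$, $\sigma$, and $s$.
\end{lem}

\begin{proof}
Let $\lambda:=\varrho_0/(2+2Y)$. We extend $\tilde P$ to the closed $\lambda$-neighborhood $\Sigma'$ of $\Sigma$, constant along rays. This increases the integral by at most $C\lambda(1+Y)\le C$.

By the coarea formula, there is $a\in(2\sigma,3\sigma)$ with $\Hone(\{h=a\})\le\delta X/\sigma$. The compact set $\{h=a\}$ is nonempty, since otherwise $V$ would map $\Sigma$ into $\N$, contradicting the assumption on the boundary. We cover it by finitely many closed discs that meet it and have total radius $\rho\le\delta(1+X/\sigma)$. Whenever two discs intersect, we replace them by a disc that contains both and whose radius is the sum of the two radii. In this way the discs become disjoint. Their complement in $\R^2$ is connected and unbounded, and it does not meet the boundary of the bounded open set $\{h>a\}$. Hence the discs also cover $\{h>a\}$, and $V$ takes values in $\N$ on the part of $\Sigma'$ outside their interiors.

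It suffices to prove
\begin{equation}\label{growth}
\frac12\int_{\Sigma'}\big(|\nabla V|-1\big)^2dy\ge c_0\log\frac\lambda{2\rho}-\ell\lambda,
\end{equation}
because $\log\frac{\lambda}{2\rho}\ge|\log\delta|-X/\sigma-Y-C$. We may assume $\rho<\lambda/2$. We dilate all discs about their centers at a common rate and merge them as above when they touch, so that the total radius is $\rho e^u$ for $0\le u\le\log\frac\lambda{2\rho}$. There are finitely many mergers, and the discs remain in the interior of $\Sigma'$.

For each $u$, the map $V$ is non-contractible on the boundary of at least one disc. Otherwise we could fill in all discs and obtain a continuous map $\Sigma'\to\N$ with the same boundary values, which is impossible. Let $r\le\rho e^u$ be the radius of such a disc. By Lemma \ref{algebra}(iv) and Jensen's inequality, for almost every $u$ the integral of $\frac12(|\nabla V|-1)^2$ over its boundary is at least
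\[
\frac{(\ell-2\pi r)_+^2}{4\pi r}\ge\frac{c_0}r-\ell.
\]
The annuli swept out by the discs are disjoint, and $dr=r\,du$. Integrating $c_0-\ell\rho e^u$ in $u$ gives (\ref{growth}).
\end{proof}

Next we compare the loops of $Q$ and $P$. On each circle, $\sup|v|^2\le C\int(|v|^2+|v||\partial_\theta v|)\,d\theta$. Integrating over all meridians at a fixed time, we get
\[
\iint\sup_{\Phi(t,z,\partial\DD_r)}|v|^2\,dz\,dr\le C\|v\|\big(\|v\|+\|\nabla v\|\big).
\]
We apply this to $v=Q-P$ and to $v=\dist(Q,\N)$. By (\ref{apriori}) and Lemma \ref{scales}, outside a set of meridians of measure at most $C\delta\Lambda\le C/\Lambda$ we have
\begin{equation}\label{good}
\dist(Q,\N)<\sigma\quad\text{and}\quad|Q-P|<\sigma\qquad\text{on the meridian.}
\end{equation}
On such a meridian, $\dist(P,\N)<2\sigma$, and the loops $\Pi(Q)$ and $U$ are homotopic in $\N$.

To bound the deficit at time $t$, we attach to a normal disc the cylinder traced by its boundary during $[0,t]$. The result is a disc whose boundary lies at time $0$, where the topology is known. Stretching the cylinder trades time derivatives for space derivatives, as in the product estimate of Sandier and Serfaty \cite{SS}.

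\begin{lem}\label{deficit}
For every $\beta\ge1$ there is a constant $C_\beta$ such that, for all $t\in[0,T]$,
\[
\sD(t)\le\frac C\beta\int_0^t\|D_tQ\|^2dt'+C_\beta\Big(M+p+\alpha(t)+\int_0^t(\sC+\alpha)\,dt'\Big),
\]
where $C$ does not depend on $\beta$.
\end{lem}

\begin{proof}
Let $\mathcal G$ be the set of all $(z,r)$ for which, at time $0$, the loop $Q$ is essential and (\ref{good}) holds. Its complement has measure at most $CM/\Lambda$. For each $(z,r)$ we define a Lipschitz map on $\Sigma:=\overline{\DD}_{re^{\beta t}}$ by
\[
\tilde P(y):=\begin{cases}P\big(t,\Phi(t,z,y)\big)&\text{if }|y|\le r,\\[2pt]
P\big(t',\Phi(t',z,ry/|y|)\big)&\text{if }|y|=re^{\beta(t-t')},\ 0\le t'\le t.\end{cases}
\]
Let $V$, $X$, $Y$ be as in Lemma \ref{balls}, and let $N:=\int_{\Sigma\setminus\DD_r}|\nabla V|^2dy$. For $(z,r)\in\mathcal G$ the lemma applies. Since $|\log\delta|=\Lambda-p$, it gives
\begin{equation}\label{pointwise}
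\big(c_0\Lambda-m(t,z)\big)_+\le c_0p+\frac12N+C_\beta(1+X+Y).
\end{equation}

We integrate the three errors over $(z,r)$. Since $B\circ\Phi=\partial_t\Phi$ on the meridians, polar coordinates give
\[
N=\int_0^t\int_0^{2\pi}\big(\beta^{-1}|D_tU|^2+\beta|\partial_\theta U|^2\big)\,d\theta\,dt'.
\]
The meridians fill the shell $\{r_0<d<2r_0\}$, on which $|\nabla U|\le Cd|\nabla U|$. Hence
\begin{equation}\label{N}
\iint N\,dz\,dr\le C\int_0^t\big(\beta^{-1}\|D_tU\|^2+\beta\,\sC\big)\,dt'.
\end{equation}
For $X$, we use $|\nabla P|\le C/\delta$, $|\bad|\le C\delta^2\alpha$, and the Cauchy--Schwarz inequality:
\begin{align}
\iint X\,dz\,dr&\le C\delta^{-2}|\bad(t)|+C_\beta\int_0^t\big(\delta^{-2}|\bad|+\delta^{-1}|\bad|^{1/2}\|D_tP\|\big)\,dt'\nonumber\\
&\le C\alpha(t)+C_\beta\int_0^t\big(\alpha+\alpha^{1/2}\|D_tP\|\big)\,dt'.\label{X}
\end{align}
Finally, $|\nabla U|\le C\eta_\delta*|\nabla Q|$ and $\delta<r_0/2$. Definition \ref{prepared}(ii) therefore gives
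\begin{equation}\label{Y}
\iint Y\,dz\,dr\le C_\beta\int_{\{d(0,\cdot)>r_0/2\}}|\nabla Q_0|^2\le C_\beta M.
\end{equation}

Now integrate (\ref{pointwise}) over $\mathcal G$, and use $(c_0\Lambda-m)_+\le c_0\Lambda$ on its complement. By Young's inequality, the term $C_\beta\alpha^{1/2}\|D_tP\|$ is at most $\beta^{-1}\|D_tP\|^2+C_\beta\alpha$. Lemma \ref{scales}(iv) completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{proof}
\emph{A Gr\"onwall estimate at each scale.} Fix $p$. Lemmas \ref{coercive} and \ref{stability} give
\[
c\,\sC(t)+\sD(t)+\frac13\int_0^t\|D_tQ\|^2dt'\le(1+\mu)\sD(t)+C\Big(M+\alpha(t)+\int_0^t(\sC+\sD+\alpha)\,dt'\Big).
\]
We estimate $\sD(t)$ on the right by Lemma \ref{deficit}. Here we fix $\beta$, independently of $\eps$, $M$, and $p$, so large that the dissipation term can be absorbed on the left. Gr\"onwall's lemma then yields, for all $t\in[0,T]$,
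\begin{equation}\label{gronwall}
\sC_p(t)+\sD_p(t)+\int_0^t\|D_tQ\|^2dt'\le C\Big(M+p+\alpha_p(t)+\int_0^T\alpha_p\,dt'\Big).
\end{equation}

\smallskip
\emph{Iteration over the scales.} Fix $t$, and let
\[
\Psi_p:=\sum_{q=0}^p\Big(\alpha_q(t)+\int_0^T\alpha_q\,dt'\Big).
\]
By Lemma \ref{scales}(v), $\sum_{q\le p}\alpha_q\le C(\sC_p+\alpha_p)$ at every time. We combine this with (\ref{gronwall}), both at time $t$ and integrated over $[0,T]$. This gives a constant $C_1>1$ such that
\[
\Psi_p\le C_1\big(M+p+\Psi_p-\Psi_{p-1}\big)\qquad\text{for }1\le p\le p_*.
\]
With $\vartheta:=1-1/C_1\in(0,1)$, this reads $\Psi_{p-1}\le\vartheta\Psi_p+M+p$. By Lemma \ref{scales}(i), $\Psi_{p_*}\le C\Lambda^2$. Since $p_*=\lfloor\Lambda/2\rfloor$, iteration gives
\[
\Psi_0\le C\Lambda^2\vartheta^{p_*}+\sum_{p\ge1}\vartheta^{p-1}(M+p)\le CM.
\]
From now on we take $p=0$, that is, $\delta=\eps$. By (\ref{gronwall}), we have shown that
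\begin{equation}\label{final}
\sup_{[0,T]}\big(\sC+\sD+\alpha\big)+\int_0^T\|D_tQ\|^2dt\le CM.
\end{equation}

\smallskip
\emph{Proof of (i).} All terms except the twist are bounded directly by (\ref{final}) and $\nabla Q=\nabla U+\nabla R$. For the twist, we use $|\Pi(Q)-U|\le C|Q-P|$ to get
\[
|\tw(\Pi(Q),\nabla Q)|\le|\tw|+C|\nabla R|+C\delta^{-1}|Q-P|,
\]
and apply Lemma \ref{scales}(ii).

\smallskip
\emph{Proof of (ii).} We may assume $t>0$. Let $\mathcal G'$ be the set of all $(z,r)\in\mathcal G$ for which, at time $t$, (\ref{good}) holds and $Q$ is not essential. Then $\sT(t)\le|\mathcal G'|+CM/\Lambda$. For $(z,r)\in\mathcal G'$, we restrict the map $\tilde P$ from the proof of Lemma \ref{deficit}, with $\beta=1$, to the annulus $\{r\le|y|\le re^t\}$. The map $V$ is contractible on the inner circle and non-contractible on the outer one. Lemma \ref{balls} gives
\[
c_0\Lambda\le\tfrac12N+C(1+X+Y).
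\]
The bounds (\ref{N}) and (\ref{X}) still hold, and the inner circle adds at most $C\sC(t)$ to (\ref{Y}). Integrating over $\mathcal G'$ and using (\ref{final}) and Lemma \ref{scales}(iv), we obtain $\Lambda|\mathcal G'|\le CM$.

\smallskip
\emph{Proof of (iii).} Let $\|\varphi\|_{C^1}\le1$. By (\ref{final}) and the Cauchy--Schwarz inequality,
\[
\int\big||\nabla Q|^2-|\nabla U|^2\big|+\int d\,|\nabla U|^2+\int_{\omega(t)}|\partial_\tau U|^2\le C\sqrt{M\Lambda}.
\]
In $\omega(t)$ we have $|\varphi J-\varphi(\gamma)|\le Cd$. Hence, up to an error $C\sqrt{M\Lambda}$,
\[
\frac12\int\varphi|\nabla Q|^2\quad\text{equals}\quad\int_{\Gamma(t)}\varphi\,\Big(\frac12\int_\DD|\nabla_yU|^2dy\Big)d\Hone.
\]
By (\ref{mident}) and (\ref{final}), the last expression differs from $c_0\Lambda\int_{\Gamma(t)}\varphi\,d\Hone$ by at most $CM$. This proves the first estimate.

Finally, Lemmas \ref{coercive} and \ref{stability} and (\ref{final}) give $|\sE(t)|\le CM$. By (\ref{cal1}), (\ref{apriori}), and (i), we have $|\int(w-1)e_\eps(Q)|\le C\sqrt{M\Lambda}$. The second estimate follows.
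\end{proof}

\subsection{Compactness and the lifetime of planar loops}

We close with two consequences of the theorem. The first concerns the fields themselves.

\begin{cor}\label{compact}
Suppose that the initial excess in Theorem \ref{main} is bounded as $\eps\to0$. Then a subsequence of the solutions $Q_\eps$ converges in $C([0,T];L^1(\Omega))$ to an $\N$-valued field $Q_*$. For every $t\in[0,T]$, we have $\int d^2|\nabla Q_*(t)|^2\le C$, and $Q_*(t)$ is non-contractible on almost every meridian of $\Gamma(t)$.
\end{cor}

\begin{proof}
By Theorem \ref{main}(i), $Q_\eps$ is bounded in $L^\infty(0,T;W^{1,1}(\Omega))$, and $\partial_tQ_\eps=D_tQ_\eps-B_j\partial_jQ_\eps$ is bounded in $L^2(0,T;L^1(\Omega))$. The Arzel\`a--Ascoli theorem gives a convergent subsequence. The limit is $\N$-valued by (\ref{apriori}), and the weighted bound follows by lower semicontinuity.

Fix $t$. We pass to a further subsequence along which the numbers $\sT(t)$ are summable and $Q_\eps(t)\to Q_*(t)$ in $L^1$ on almost every meridian. On almost every meridian, $Q_\eps(t)$ is then eventually essential. By Fatou's lemma, it also has a subsequence that is bounded in $H^1$ on that meridian, and hence converges uniformly. The limit loop is therefore non-contractible.
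\end{proof}

For planar loops, the description of the energy holds for all times.

\begin{cor}
Let $\Gamma(0)\subset(0,1)^3$ be a smooth simple closed curve that lies in a plane and encloses the area $\mathcal A$. Let $Q_\eps$ solve (\ref{flow}) with the data of Lemma \ref{data}, and set
\[
T_*:=\frac{\mathcal A}{\pi(2+L)}.
\]
Then $E_\eps[Q_\eps(t)]/|\log\eps|$ converges to $\mu c_0|\Gamma(t)|>0$ for $t<T_*$, and to $0$ for $t\ge T_*$.
\end{cor}

\begin{proof}
By the theorems of Gage and Hamilton \cite{GH} and Grayson \cite{Gr}, an embedded planar curve moving by curvature stays smooth and embedded until it shrinks to a round point. It remains in the convex hull of $\Gamma(0)$. Under (\ref{csf}) the enclosed area decreases at the rate $2\pi\mu$, so the extinction time is $T_*$. The data of Lemma \ref{data} remain admissible for small $\eps$ when $r_0$ is decreased. Hence Theorem \ref{main} applies on $[0,T]$ for every $T<T_*$. The statement for $t\ge T_*$ follows because $E_\eps$ is nonnegative and nonincreasing, and $|\Gamma(t)|\to0$ as $t\nearrow T_*$.
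\end{proof}

\end{document}
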